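\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}

\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}

\newcommand{\qG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Gin}{\mathrm{Gin}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tH}{\widetilde H}

\begin{document}

\title{Ginibre universality for non-Hermitian matrix models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Complex random matrices with density proportional to $\exp(-N\re\Tr V(X,X^*))$ are studied for general confining potentials, without convexity, symmetry or a small parameter. Every such matrix is shown to be, up to a negligible error in total variation, the sum of a bounded matrix and an independent Ginibre matrix whose strength does not decrease with $N$. It follows that the regulariser in the quaternionic Green's function may be removed after the high-dimension limit, and that the local eigenvalue statistics in the bulk are those of the Ginibre ensemble. The single ring ensembles of Feinberg and Zee are a special case. The same decomposition gives sine-kernel statistics for Hermitian multi-matrix models beyond the perturbative regime.
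\end{abstract}

\section{Introduction}
The eigenvalues $\lambda_1,\dots,\lambda_N$ of a large random matrix $X$ can be examined on two scales. One may ask for the limit of the spectral density
\[
\varrho(\lambda;X)=\frac1N\sum_i\delta(\lambda_i-\lambda),
\]
or one may magnify the spectrum until single eigenvalues are visible, and ask whether their statistics are universal. In the Hermitian theory both questions have been answered for the two classical families of ensembles: matrices with independent entries \cite{Joh,EPRSY}, and matrix models, whose density is proportional to $\exp(-N\Tr V(X))$ \cite{PS,DKMVZ}.

Without Hermiticity even the first question is delicate. Rogers \cite{Rogers} proved sum and product rules for a quaternionic Green's function, which describes a smoothed density $\varrho_\eps$. He observed that correct predictions result from putting $\eps=0$ and reading off the support as the region where the hypercomplex part survives, and he identified the exchange of the limits $N\to\infty$ and $\eps\to0$ as the main obstacle to a proof. For ensembles built from independent entries much is now known. The limiting density has been established for deformations \cite{Sniady,TV10}, variance profiles \cite{HanSong} and polynomials \cite{Han1,CKMYZ,Han2}, and complex matrices with i.i.d.\ entries have Ginibre statistics in the bulk \cite{TV15,MO}.

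Far less is known about the second family,
\begin{equation}\label{model}
\Pb(dX)\propto\exp\big(-N\re\Tr V(X,X^*)\big)\,dX,\qquad X\in\C^{N\times N}.
\end{equation}
Here the potential couples the eigenvalues to the triangular part of the Schur form. In contrast to Hermitian or normal \cite{AHM} matrix models, there is in general no explicit Coulomb gas to analyse. For the potentials $V=v(X^*X)$ of Feinberg and Zee \cite{FZ}, the limiting density is given by the single ring theorem \cite{GKZ}, which holds on all mesoscopic scales \cite{BES}. To our knowledge, local statistics have been found only in exactly solvable cases (see \cite{KK}) and for modifications of the elliptic Gaussian weight by a function of $\Tr X^*X$ \cite{ACV}.

In this paper we prove both the exchange of limits and bulk universality for (\ref{model}), and more generally whenever the logarithm of the density is analytic on the scale of the operator norm. The reason is that all these ensembles fall under the sum rule: each of them can be written as $D_N+\sqrt t\,A_N$, where $A_N$ is a Ginibre matrix independent of $D_N$ and $t>0$ is \emph{fixed}. With so large a Gaussian component, nothing needs to be known about $D_N$ except a bound on its norm.

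Producing a Gaussian component by running the heat equation backwards is an idea of Erd\H{o}s, P\'ech\'e, Ram\'irez, Schlein and Yau \cite{EPRSY}. They applied it to each entry of a Wigner matrix, for a time that vanishes with $N$. We apply it to the logarithm of the joint density, and show that the first $N$ terms of the resulting series grow only geometrically. The argument works equally for several interacting Hermitian matrices, where universality was obtained for small interactions by Figalli and Guionnet \cite{FG}.

Section 2 contains the theorems and some examples, Section 3 the proofs, and Section 4 an account of what remains open. We first fix some notation.

\subsection*{Notation}
We write $\|\cdot\|$ for the operator norm and $\av{X}=N^{-1}\Tr X$. Given $X$, $\lambda\in\C$ and $\eps>0$, put
\[
Y=X-\lambda,\qquad H=(Y^*Y+\eps^2)^{-1},\qquad \tH=(YY^*+\eps^2)^{-1}.
\]
The quaternionic Green's function of \cite{Rogers} is
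\[
\qG(\lambda+\eps j;X)=\alpha+\beta j,\qquad \alpha=\av{HY^*},\quad\beta=\eps\av{H}.
\]
With $\Phi=\frac12\av{\log(Y^*Y+\eps^2)}$ we have $\beta=\partial_\eps\Phi$. The regularised spectral density is the probability density
\[
\varrho_\eps(\lambda;X)=-\frac1\pi\frac{\partial\alpha}{\partial\overline\lambda}=\frac1{2\pi}\Delta_\lambda\Phi=\frac{\eps^2}{\pi}\av{H\tH}.
\]

The Ginibre process $\Gin$ is the determinantal point process on $\C$ with kernel
\[
\cK(z,w)=\pi^{-1}\exp\big(z\overline w-|z|^2/2-|w|^2/2\big).
\]
Seen from one of its points, the remaining points form the determinantal process $\Gin^0$ with kernel $\cK(z,w)-\pi\cK(z,0)\cK(0,w)$. Point configurations carry the vague topology.

The letter $E$ denotes one of two real Euclidean spaces. In the \emph{complex case}, $E=\C^{N\times N}$ and $(X,Y)=2\re\av{X^*Y}$. In the \emph{Hermitian case}, $E$ consists of $m$-tuples of Hermitian matrices, with $m$ fixed, $(X,Y)=\sum_i\av{X_iY_i}$ and $\|X\|=\max_i\|X_i\|$. Gradients refer to this inner product. We let $A_N$ be the Gaussian element of $E$ with density proportional to $\exp(-N^2(A,A)/2)$, so that $A_N$ is a Ginibre matrix or a tuple of GUE matrices, with entries of variance $1/N$. For $\Omega\subset E$, the set of points at $\|\cdot\|$-distance less than $r$ from $\Omega$ is written $\Omega^r$.

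\section{Main results}
Let $X_N$ be a random element of $E$. We assume that there are constants $K,\delta>0$ and non-empty closed sets $\Omega_N\subset\{\|X\|\le K\}$ with the following properties:
\begin{description}
\item[A1)] $\Pb(X_N\in\Omega_N)\to1$.
\item[A2)] On $\Omega_N^\delta$ the law of $X_N$ has a density $\exp(-N^2S)$, where $S=S_N$ is smooth.
\item[A3)] For all $X\in\Omega_N^\delta$ and $n\ge0$, the derivatives of $u=\nabla S$ satisfy
\[
\big\|d^nu(X)[Y_1,\dots,Y_n]\big\|\le K^{n+1}\,n!\,\|Y_1\|\cdots\|Y_n\|.
\]
\end{description}
For the model (\ref{model}) with a polynomial $V$, the gradient $u$ is itself a polynomial in $X$ and $X^*$. In that case A2 and A3 hold automatically on any ball, and A1 asks only that the norm stay bounded. The same is true if the potential involves bounded deterministic matrices, or products of normalised traces.

\begin{thm}[Decomposition Formula]
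Assume A1--A3, in the complex or the Hermitian case. There are constants $t,C>0$, depending only on $K$, $\delta$ and $m$, and random $D_N\in E$ independent of $A_N$, such that $\|D_N\|\le K+\delta$ and
\[
d_{\rm TV}\big(X_N,\;D_N+\sqrt t\,A_N\big)\le\Pb(X_N\notin\Omega_N)+C2^{-N}.
\]
\end{thm}

The assumptions allow $S_N$ to vary freely with $N$, and they allow several coexisting phases, so a deterministic limiting density need not exist. Each of the next two theorems therefore has one part that holds in general, and one that uses the further assumption
\begin{description}
\item[A4)] For all $\lambda\in\C$ and $\eps>0$, $\qG(\lambda+\eps j;X_N)$ converges in probability to a non-random limit $\alpha(\lambda,\eps)+\beta(\lambda,\eps)j$.
\end{description}
Under A4 we define the \emph{bulk} to be $\cB=\{\lambda:\beta(\lambda,0+)>0\}$.

\begin{thm}[Exchange of Limits]
Assume A1--A3 in the complex case.
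\begin{enumerate}
\item[(i)] For every smooth compactly supported $\varphi$ and every $\eps>0$,
\[
\limsup_{N\to\infty}\E\left|\int\varphi(\lambda)\big(\varrho(\lambda;X_N)-\varrho_\eps(\lambda;X_N)\big)\,d^2\lambda\right|\le\frac{\eps}{2\pi\sqrt t}\,\|\Delta\varphi\|_{L^1}.
\]
\item[(ii)] Under A4, $\varrho(\,\cdot\,;X_N)$ converges weakly in probability to a probability density $\rho\le1/(\pi t)$. The set $\cB$ is open and $\rho$ vanishes outside it. On $\cB$ the function $\rho$ is positive and real analytic, and
\[
\rho(\lambda)=-\frac1\pi\lim_{\eps\to0}\frac{\partial}{\partial\overline\lambda}\,\alpha(\lambda,\eps).
\]
\end{enumerate}
\end{thm}

Our principal result concerns the scale of individual eigenvalues.

\begin{thm}[Bulk Universality]
Assume A1--A3 in the complex case.
\begin{enumerate}
\item[(i)] Let $\lambda_I$ be an eigenvalue of $X_N$ chosen uniformly at random, and let $\Xi_{N,\eps}$ be the configuration of points
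\[
\sqrt{\pi N\varrho_\eps(\lambda_I;X_N)}\;(\lambda_i-\lambda_I),\qquad i\ne I.
\]
For every bounded continuous function $F$ of a point configuration,
\[
\lim_{\eps\to0}\limsup_{N\to\infty}\big|\E F(\Xi_{N,\eps})-\E F(\Gin^0)\big|=0.
\]
\item[(ii)] Under A4, for every $\lambda\in\cB$ the points $\sqrt{\pi N\rho(\lambda)}\,(\lambda_i-\lambda)$ converge in law to $\Gin$.
\end{enumerate}
\end{thm}

In the Hermitian case the decomposition can be combined with known results on the deformed GUE.

\begin{thm}[Multi-Matrix Models]
Let $X_N=(M_1,\dots,M_m)$ satisfy A1--A3 in the Hermitian case, and suppose that the spectral distribution of $M_1$ converges in probability to a non-random limit. Then the limit has a continuous density $\rho$. Wherever $\rho(x)>0$, the rescaled eigenvalues $N\rho(x)(\lambda_i(M_1)-x)$ converge in law to the sine process.
\end{thm}

\subsection*{Examples}
\textbf{Polynomial Potentials:}\\
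Consider (\ref{model}) with
\begin{equation}\label{pot}
V=g_1(X^*X)^p+g_2(XX^*-X^*X)^2+V_0,\qquad p\ge1,\quad g_1>0,\quad g_2\ge0.
\end{equation}
Here $V_0$ is any fixed polynomial in $X$, $X^*$ and finitely many deterministic matrices of bounded norm, of degree less than $2p$ in $(X,X^*)$. Lemma 4 below shows that the norm stays bounded, so A1--A3 hold. Theorems 2(i) and 3(i) thus apply for all values of the couplings, however far $V$ is from being convex.

\medskip\noindent\textbf{The Single Ring:}\\
Take $V=v(X^*X)$, where $v$ is any non-constant real polynomial with positive leading coefficient. This is a case of (\ref{pot}). The spectral distribution of $X_N^*X_N$ converges to an equilibrium measure $\nu$, which may have several cuts. By bi-unitary invariance $X_N$ converges in $*$-moments to an $R$-diagonal element, so A4 holds. Put
\[
r_-=\Big(\int y^{-1}\,d\nu(y)\Big)^{-1/2},\qquad r_+=\Big(\int y\,d\nu(y)\Big)^{1/2}.
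\]
For $r_-<|\lambda|<r_+$, Haagerup and Schultz \cite[Section 4]{HS} show that $\beta(\lambda,0+)=s/(s^2+|\lambda|^2)$, where $s>0$ solves $\int(y+s^2)^{-1}d\nu(y)=(|\lambda|^2+s^2)^{-1}$. The open annulus is therefore contained in $\cB$. By Theorem 3(ii), the Feinberg--Zee ensemble has Ginibre statistics at every point of this annulus.

\medskip\noindent\textbf{Sum and Product Rules:}\\
Suppose that $X_N$ satisfies A1--A3, and that $B_N$, $C_N$ and $C_N^{-1}$ are deterministic and of bounded norm. An affine change of variables shows that $B_N+C_NX_N$ satisfies A1--A3 too, with gradient $(C_N^*)^{-1}u(C_N^{-1}(X-B_N))$. No normality of $B_N$ or $C_N$ is needed. In particular $X_N$ may be a complex Gaussian elliptic matrix with correlation $\tau<1$. For these sums and products Theorem 2 justifies the recipe of \cite{Rogers}, including its rule for the support, and Theorem 3 gives the local statistics.

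\section{Proof of main results}

\subsection{Proof of decomposition formula}
We use only two properties of $E$. There is a constant $C_0$ such that
\begin{equation}\label{basic}
|(X,Y)|\le C_0\|X\|\|Y\|,\qquad \E\|A_N\|^{2N}\le C_0^{2N}.
\end{equation}
The second follows from the boundedness of $\E\|A_N\|$ and Gaussian concentration of the norm.

Let $W_s$ be the Brownian motion in $E$ for which $W_1$ has the law of $A_N$. Its generator is $\frac12\cL$, where $\cL$ is $N^{-2}$ times the Laplacian of $E$. A function $\exp(-N^2S(t,X))$ solves the heat equation $\partial_tf=\frac12\cL f$ precisely when the first of the following equations holds:
\begin{equation}\label{HJ}
\partial_tS=\tfrac12\cL S-\tfrac12(u,u),\qquad \partial_tu=\tfrac12\cL u-du[u].
\end{equation}
Here $u=\nabla S$, and the second equation is the gradient of the first. We now drop the index $N$ from $S$ and $\Omega$. The formal solution $\sum_kt^kS_k$ of (\ref{HJ}) is given on $\Omega^\delta$ by
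\begin{equation}\label{rec}
S_0=S,\qquad (k+1)S_{k+1}=\tfrac12\cL S_k-\tfrac12\sum_{i+l=k}(u_i,u_l),\qquad u_k=\nabla S_k.
\end{equation}
Each step costs two derivatives, so a direct estimate would give factorial growth. The next lemma shows that this does not set in before order $N$.

\begin{lem}
There is a constant $C_1$, depending only on $K$ and $C_0$, such that on $\Omega^\delta$
\[
\|u_k\|\le C_1^{k+1}\quad(0\le k\le N),\qquad |S_k|\le C_1^{k+1}\quad(1\le k\le N).
\]
\end{lem}

The proof uses the stochastic control representation of (\ref{HJ}), as in \cite{BD}, but at the level of formal series. For (\ref{HJ}) forward in time with convex matrix potentials, see \cite{Jekel}.

\begin{proof}
Fix $X\in\Omega^\delta$. Expanding in $Y$, regard $S(t,Y)=\sum_kt^kS_k(X+Y)$ and $u(t,Y)=\sum_kt^ku_k(X+Y)$ as formal power series in $(t,Y)$. They satisfy (\ref{HJ}). For $s\in[0,1]$ define formal series in a new variable $\theta$ by
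\begin{equation}\label{ZM}
Z_s=\theta W_s-\theta^2\int_0^sM_r\,dr,\qquad M_s=u\big(\theta^2(1-s),Z_s\big).
\end{equation}
The coefficient $M_s^{(n)}$ of $\theta^n$ is a polynomial in $s,Z_s^{(1)},\dots,Z_s^{(n)}$. Hence (\ref{ZM}) determines all coefficients recursively, and their suprema over $s$ have finite moments of every order.

We may apply It\^o's formula order by order. By (\ref{HJ}), the drift of $M_s$ is
\[
\theta^2\big(-\partial_tu-du[u]+\tfrac12\cL u\big)=0.
\]
In the same way, the drift of $S(\theta^2(1-s),Z_s)$ is $-\frac12\theta^2(M_s,M_s)$. With $\mathcal F_s$ the filtration of $W$, it follows that
\begin{align}
M_s&=\E\big[u(0,Z_1)\,\big|\,\mathcal F_s\big],\label{mart}\\
\sum_{k\ge1}\theta^{2k}S_k(X)&=\E\int_0^1\big(u(0,rZ_1),Z_1\big)\,dr+\frac{\theta^2}2\,\E\int_0^1(M_s,M_s)\,ds.\label{value}
\end{align}

For a series $F=\sum_n\theta^nF^{(n)}$ with random coefficients put
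\[
[F]=\sum_{n=0}^{2N}\theta^n\,\big\|\,\|F^{(n)}\|\,\big\|_{L^{2N/n}},
\]
where the exponent is $\infty$ for $n=0$. Write $\preceq$ for comparison of coefficients up to order $2N$. If $T$ is a multilinear map of norm at most one, H\"older's inequality gives $[T(F_1,\dots,F_l)]\preceq[F_1]\cdots[F_l]$. All the exponents are at least one, so conditional expectation does not increase $[F]$.

Let $z=[Z_1]$. From A3, (\ref{mart}), (\ref{ZM}) and (\ref{basic}) we obtain
\[
[M_s]\preceq\frac{K}{1-Kz},\qquad z\preceq C_0\theta+\frac{K\theta^2}{1-Kz}.
\]
Let $z_*$ be the power series without constant term that satisfies the last relation with equality. Induction on the order gives $z\preceq z_*$. By the implicit function theorem $z_*$ has a positive radius of convergence, and it depends only on $K$ and $C_0$. The same is then true of $m_*=K/(1-Kz_*)$.

Now $M_0=\sum_k\theta^{2k}u_k(X)$ is majorised by $m_*$, and (\ref{value}) is majorised by $C_0z_*m_*+C_0\theta^2m_*^2/2$, in both cases up to order $2N$. This proves the lemma.
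\end{proof}

\begin{proof}[Proof of Theorem 1]
Choose $t\in(0,1]$ so small that
\[
C_1t\le\tfrac14,\qquad 2C_1t\le\delta/8,\qquad C_0\sqrt t\le\delta/16.
\]
For $|s|\le t$, of either sign, define on $\Omega^\delta$
\[
\widehat S_s=\sum_{k<N}s^kS_k,\qquad \widehat u_s=\nabla\widehat S_s,\qquad f_s=\exp(-N^2\widehat S_s).
\]
Thus $f_0$ is the density of $X_N$. By Lemma 1, $\|\widehat u_s\|\le2C_1$. By (\ref{rec}) and Lemma 1,
\begin{equation}\label{res}
\partial_s\widehat S_s-\tfrac12\cL\widehat S_s+\tfrac12(\widehat u_s,\widehat u_s)
=-Ns^{N-1}S_N+\tfrac12\sum_{\substack{i,l<N\\ i+l\ge N}}s^{i+l}(u_i,u_l)=O(N^24^{-N}),
\end{equation}
where $S_N$ is the coefficient defined in (\ref{rec}).

Let $T$ be the first time that $\|W_s\|=\delta/4$, and let $X\in\Omega^{\delta/2}$. Until time $T$ the path $X+W_s$ stays in $\Omega^\delta$. Put $\mathsf u_s=\widehat u_{-s}(X+W_s)$ for $s<T$, and $\mathsf u_s=0$ afterwards. Apply It\^o's formula to $\widehat S_{-s}(X+W_s)$ and use (\ref{res}). On the event $\{T>t\}$ this gives
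\[
\frac{f_{-t}(X+W_t)}{f_0(X)}=e^{O(2^{-N})}\,\mathcal E,\qquad
\mathcal E=\exp\left(-N^2\int_0^t(\mathsf u_s,dW_s)-\frac{N^2}2\int_0^t(\mathsf u_s,\mathsf u_s)\,ds\right).
\]
By Girsanov's theorem $\mathbb Q=\mathcal E\,\Pb$ is a probability measure, under which $W'_s=W_s+\int_0^s\mathsf u_r\,dr$ has the original law of $W$. If $T\le t$, then $\|W'_T\|\ge\delta/8$. Doob's inequality and (\ref{basic}) therefore give
\[
\mathbb Q(T\le t)\le(8C_0\sqrt t/\delta)^{2N}\le4^{-N},
\]
and likewise $\Pb(T\le t)\le4^{-N}$.

Let $\gamma(dY)=\Pb(W_t\in dY,\ T>t)$. This measure is symmetric, is carried by $\{\|Y\|<\delta/4\}$, has mass at least $1-4^{-N}$, and is dominated by the law of $\sqrt t\,A_N$. We have shown that
\begin{equation}\label{conv}
f_{-t}*\gamma=\big(1+O(2^{-N})\big)f_0\qquad\text{on }\Omega^{\delta/2}.
\end{equation}
Let $g$ equal $f_{-t}$ on $\Omega^{\delta/4}$ and zero elsewhere, and let $D_N$ have density $g/\int g$. The function $g*\gamma$ vanishes outside $\Omega^{\delta/2}$ and is at most $f_{-t}*\gamma$ inside it. Integrating (\ref{conv}) gives $\int g\le1+O(2^{-N})$.

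On $\Omega$ we have $g*\gamma=f_{-t}*\gamma$. The density of $D_N+\sqrt t\,A_N$ on $\Omega$ is therefore at least
\[
\frac{g*\gamma}{\int g}\ge\big(1-O(2^{-N})\big)f_0,
\]
which implies the stated bound in total variation.
\end{proof}

\subsection{Preliminaries for sums of deterministic and Ginibre matrices}
In this subsection $D_N$ is deterministic and we work in the complex case. Let $\cM$ be the set of all $*$-distributions that are limits of matrices of norm at most $K+\delta$, along some sequence of sizes tending to infinity. It is compact for the convergence of $*$-moments. We realise a point of $\cM$ as an element $d$ of a von Neumann algebra with tracial state, again written $\av{\cdot}$. Let $\mathsf c$ be a circular element free from $d$. We write $\alpha_s,\beta_s,\Phi_s$ and $\rho_{s,\eps}$ for the functions $\alpha,\beta,\Phi$ and $\varrho_\eps$ of the operator $d+\sqrt s\,\mathsf c$. Three known facts will be used when $D_N\to d$ and $s>0$.
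\begin{description}
\item[Asymptotic freeness.] The matrices $D_N+\sqrt s\,A_N$ converge in $*$-moments to $d+\sqrt s\,\mathsf c$, in probability (see \cite{MS}). Their norms stay bounded, so $\qG$ and $\varrho_\eps$ also converge in probability, locally uniformly in $\lambda$ for each $\eps>0$.
\item[\'Sniady's theorem.] The spectral density of $D_N+\sqrt s\,A_N$ converges weakly in probability to the Brown measure $\rho_s=(2\pi)^{-1}\Delta\Phi_s(\cdot,0+)$ \cite[Theorem 6]{Sniady}. This is a probability measure, and is the weak limit of $\rho_{s,\eps}$ as $\eps\to0$.
\item[The sum rule.] With $\eta=\eps+s\beta_s(\lambda,\eps)$,
\begin{equation}\label{sum}
\alpha_s(\lambda,\eps)=\alpha_0(\lambda,\eta),\qquad\beta_s(\lambda,\eps)=\beta_0(\lambda,\eta).
\end{equation}
For $\eps>\sqrt s$ this is \cite[Theorem 2]{Rogers} with $\tau=0$. Both sides are real analytic in $\eps$, so it holds for all $\eps>0$.
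\end{description}
From now on $H$ and $\tH$ are formed from $Y=d-\lambda$, or from $Y=D-\lambda$ for a matrix $D$, with $\eta$ in place of $\eps$. Put
\begin{equation}\label{abc}
a=\av{H^2},\qquad b=\av{YH^2},\qquad c=\eta^2\av{H\tH},\qquad\sigma=c+\frac{|b|^2}{a}.
\end{equation}

We need one global and one local statement. The description of $\rho_t$ in the first is due to Zhong \cite{Zhong} and to Belinschi, Yin and Zhong \cite{BYZ}. We include a proof because we need uniformity in $d$.

\begin{lem}
Let $d\in\cM$ and $\cB=\{\lambda:\beta_t(\lambda,0+)>0\}$.
\begin{enumerate}
\item[(i)] $\cB$ is open, and consists of those $\lambda$ for which $t\av H=1$ has a solution $\eta>0$.
\item[(ii)] $\rho_t$ has a density, which vanishes outside $\cB$. On $\cB$ it equals $\sigma/\pi$, evaluated at this $\eta$, and is positive, real analytic and at most $1/(\pi t)$. Moreover $\rho_{t,\eps}\to\rho_t$ pointwise on $\cB$.
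\item[(iii)] $0\le\Phi_t(\lambda,\eps)-\Phi_t(\lambda,0+)\le\eps/\sqrt t$, and $\sup_{d\in\cM}\|\rho_{t,\eps}-\rho_t\|_{L^1}\to0$ as $\eps\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
By (\ref{sum}), $\eta$ solves
\begin{equation}\label{eta}
\eps/\eta+s\av H=1,
\end{equation}
whose left side is strictly decreasing in $\eta$. Let $h(\lambda)=\sup_{\eta>0}\av H$, a lower semicontinuous function. As $\eps$ decreases to zero, $\eta$ decreases to the positive root of $s\av H=1$ if $h>1/s$, and to zero otherwise. Since $\beta_s=(\eta-\eps)/s$, we find that $\cB=\{h>1/t\}$, which is (i).

At fixed $\eta$ we have $\partial_{\overline\lambda}\av H=b$. Also $\partial_\eta\av H=-2\eta a$ and $\partial_\eta\alpha_0=-2\eta\overline b$. Differentiating (\ref{sum}) and (\ref{eta}) therefore gives
\begin{equation}\label{rhoeps}
\pi\rho_{s,\eps}=c+\frac{|b|^2}{a+\eps/(2s\eta^3)}.
\end{equation}
By the Cauchy--Schwarz inequality, $c\le\eta^2a$ and $|b|^2\le a(\av H-\eta^2a)$. Hence $\pi\rho_{s,\eps}\le\av H\le1/s$. It follows that $\rho_s$ has a bounded density, which agrees almost everywhere with the pointwise limit of $\rho_{s,\eps}$ wherever that limit exists.

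On $\{h>1/s\}$ the limit is $\sigma/\pi$. This is positive, and is real analytic by the implicit function theorem. On $\{h<1/s\}$ we have $\eps/\eta\to1-sh>0$, and $\eta^2a\to0$ by dominated convergence. Since (\ref{rhoeps}) is at most $\eta^2a(1+2\eta/\eps)$, the limit there is zero.

To deal with the level set $\{h=1/t\}$, note that
\[
\Phi_s(\lambda,\eps)=\Phi_0(\lambda,\eta)-\frac{(\eta-\eps)^2}{2s},
\]
because the two sides have the same derivative in $\eps$ and their difference vanishes as $\eps\to\infty$. So $\Phi_t(\cdot,0+)$ and $\Phi_{t/2}(\cdot,0+)$ coincide outside $\cB$. Both have bounded Laplacian, and so belong to $W^{2,2}_{\rm loc}$. Derivatives of Sobolev functions agree almost everywhere on a set where the functions agree. Hence $\rho_t=\rho_{t/2}$ almost everywhere outside $\cB$, and $\rho_{t/2}$ vanishes there because $h<2/t$. This proves (ii).

The first part of (iii) follows from $\beta_t^2=\eta^2\av H^2\le\av H\le1/t$. For the second, let $d_n\to d$ in $\cM$ and $\eps_n\to0$, and let $\lambda$ lie in the bulk of $d$. By strict monotonicity, the roots of (\ref{eta}) with $s=t$ for $(d_n,\eps_n)$ and for $(d_n,0)$ both converge to the root for $(d,0)$. By (\ref{rhoeps}), both corresponding densities converge to that of $d$ at $\lambda$. The bulk of $d$ has full mass, so Scheff\'e's lemma gives convergence in $L^1$. Compactness of $\cM$ completes the proof.
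\end{proof}

The second statement is a local form of the sum rule. Let $p_k$ denote the $k$-point correlation function of the eigenvalues of $D+\sqrt t\,A_N$.

\begin{lem}
Fix $t,L>0$ and $k\ge1$. Let $\|D\|\le L$ and $|\lambda|\le L$, and suppose that $t\av H=1$ for some $\eta\ge1/L$. Then, as $N\to\infty$,
\[
N^{-k}p_k\Big(\lambda+\frac{\zeta_1}{\sqrt N},\dots,\lambda+\frac{\zeta_k}{\sqrt N}\Big)=\det\Big[\sigma\cK(\sqrt\sigma\zeta_i,\sqrt\sigma\zeta_l)\Big]_{i,l=1}^k+o(1),
\]
uniformly in $D$, $\lambda$ and $|\zeta_i|\le L$.
\end{lem}

We follow the method of Maltsev and Osman \cite{MO}, who treat small $t$ under hypotheses on the resolvent of $D$. For fixed $t$, related results are in \cite{Zhang,ASS}. We give the argument in full, as the uniformity over all bounded $D$ is essential here.

\begin{proof}
By translation and scaling, and after enlarging $L$, take $\lambda=0$ and $t=1$. Then $\eta\le1$, and $a$ and $\sigma$ are bounded above and below by positive constants. Put $z_i=\zeta_i/\sqrt N$. We keep the normalisation $\av\cdot=N^{-1}\Tr$ for matrices of any size. For a square matrix $Y$ let
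\[
\bm m(Y)=\begin{pmatrix}\eta&-Y\\Y^*&\eta\end{pmatrix},\qquad
\bm m(Y)^{-1}=\begin{pmatrix}\eta\tH_Y&YH_Y\\-H_YY^*&\eta H_Y\end{pmatrix},\qquad
\cD(Y)=\det\bm m(Y)=\det H_Y^{-1}.
\]
Compressing $Y$ to a subspace of codimension at most $k$ changes $\bm m(Y)^{-1}$ by a matrix of bounded rank and norm. Such a compression of $D$ thus changes $\av H$, $a$, $b$ and $c$ by $O(1/N)$, and a shift by $z_i$ changes them by $O(N^{-1/2})$. All estimates below are uniform over these compressions.

\emph{Step 1: an exact formula.} Let $X$ be an $n\times n$ matrix with a marked eigenvalue $z$ and unit eigenvector $v$, and let $X'$ be its compression to $v^\perp$. The partial Schur decomposition has Jacobian $|\det(X'-z)|^2$ (see \cite{MO}), and the projective space of eigenlines has volume $\pi^{n-1}/(n-1)!$. For $Y$ of size $n$, define a measure on the unit sphere of $\C^n$ by
\[
\omega_Y(dv)=\frac{N^n}{\pi\,(n-1)!}\,e^{-N|Yv|^2}\,dv,
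\]
where $dv$ is the uniform probability measure. Applying the decomposition $k$ times, and integrating out the Gaussian entries above the diagonal, gives
\begin{equation}\label{exact}
p_k(z_1,\dots,z_k)=\prod_{i<l}|z_i-z_l|^2\int\prod_{i=1}^k\omega_{D^{(i-1)}-z_i}(dv_i)\;F(D^{(k)}).
\end{equation}
Here $D^{(0)}=D$, the matrix $D^{(i)}$ is the compression of $D^{(i-1)}$ to $v_i^\perp$, and
\[
F(B)=\E\prod_{i=1}^k|\det(B+A'-z_i)|^2,
\]
where $A'$ has size $N-k$ and independent complex Gaussian entries of variance $1/N$.

\emph{Step 2: the spherical integrals.} Let $Y=D^{(i-1)}-z_i$, and let $\xi$ be a centred complex Gaussian vector with covariance $H_Y/N$. In polar coordinates one sees that $\omega_Y$, once normalised, is the law of $\xi$ conditioned on $|\xi|^2=1$. Its total mass is $e^{N\eta^2}q(1)/(\pi\cD(Y))$, where $q$ is the density of $|\xi|^2$.

Now $N|\xi|^2$ is a sum of independent exponential variables whose means are bounded above and below, so the local central limit theorem holds uniformly. The mean of $|\xi|^2$ is
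\[
\av{H_Y}=1+2\re(\overline z_ib)+O(1/N),
\]
and its variance is $(a+o(1))/N$. With $\chi_i=(2\re(\overline\zeta_ib))^2/(2a)$, the mass of $\omega_Y$ is therefore
\begin{equation}\label{mass}
\frac1\pi\sqrt{\frac N{2\pi a}}\;\frac{e^{N\eta^2-\chi_i}}{\cD(D^{(i-1)}-z_i)}\,(1+o(1)).
\end{equation}

Under the normalised measure, $v^*Tv-\av{TH_Y}\to0$ in probability, uniformly over deterministic $T$ of bounded norm. Indeed, Chebyshev's inequality bounds the probability of a fixed deviation of $\xi^*T\xi$ by $O(1/N)$. The event $1\le|\xi|^2\le1+1/N$ has probability of order $N^{-1/2}$, and given any such value of $|\xi|^2$, the law of $\xi/|\xi|$ is within a constant factor of its law given $|\xi|^2=1$.

By Jacobi's identity for complementary minors, the compression $Y'$ of any $Y$ to $v^\perp$ satisfies
\[
\cD(Y')/\cD(Y)=\eta^2(v^*\tH_Yv)(v^*H_Yv)+|v^*YH_Yv|^2.
\]
Hence each ratio $\cD(D^{(l)}-z_i)/\cD(D^{(l-1)}-z_i)$ is bounded, and differs from $ca+|b|^2=a\sigma$ by an amount that tends to zero in probability. Averaging over the normalised measures, we obtain
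\begin{equation}\label{ratio}
\E\prod_{i=1}^k\frac{\cD(D^{(k)}-z_i)}{\cD(D^{(i-1)}-z_i)}=(a\sigma)^{k(k+1)/2}+o(1).
\end{equation}

\emph{Step 3: the characteristic polynomials.} Put $B=D^{(k)}$, $\zeta=\operatorname{diag}(\zeta_i)$ and $\bm Y=1\otimes B-N^{-1/2}\zeta\otimes1$. We use the duality formula (see \cite{Grela,MO})
\begin{equation}\label{dual}
F(B)=\Big(\frac N\pi\Big)^{k^2}\int_{\C^{k\times k}}e^{-N\Tr Q^*Q}\det\begin{pmatrix}Q\otimes1&-\bm Y\\\bm Y^*&Q^*\otimes1\end{pmatrix}dQ.
\end{equation}
To check it, write the determinants on both sides as Grassmann integrals in variables $\psi,\phi$. The averages over $A'$ and $Q$ produce the exponents $-N^{-1}\sum\overline\psi_{ix}\phi_{iy}\overline\phi_{ly}\psi_{lx}$ and $N^{-1}\sum\overline\psi_{ix}\psi_{lx}\overline\phi_{ly}\phi_{iy}$ respectively, and these are equal.

Write $Q=UP$ with $U$ unitary and $P=\eta+R/\sqrt N$ positive, and let $\zeta_U=U^*\zeta U$. Multiply the first block row by $U^*$ and the second block column by $U$. The determinant in (\ref{dual}) becomes
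\begin{equation}\label{det}
\det\left[1\otimes\bm m(B)+\frac1{\sqrt N}\begin{pmatrix}R&\zeta_U\\-\overline\zeta&R\end{pmatrix}\otimes1\right].
\end{equation}
Suppose first that $\|P-\eta\|\le r$, for a small constant $r$. Expand the logarithm of (\ref{det}) to second order, and subtract the same expansion at $R=0$, $U=1$, where the determinant is $\prod_i\cD(B-z_i)$. With $\Theta(U)=\Tr\zeta_U\overline\zeta-\Tr\zeta\overline\zeta$, the difference is
\[
2\sqrt N\eta\Tr R+(1-2\eta^2a)\Tr R^2+2\eta\Tr R(\overline b\zeta_U+b\overline\zeta)+c\,\Theta(U)+O\big(N^{-1/2}(1+\|R\|)^3\big).
\]
Here we used $\av H=1$, $\av{DH^2D^*}=1-\eta^2a$ and $\tH D=DH$. After including the weight $e^{-N\Tr P^2}$, the integrand is $e^{-kN\eta^2}\prod_i\cD(B-z_i)$ times
\[
\exp\Big(-2\eta^2a\Tr R^2+2\eta\Tr R(\overline b\zeta_U+b\overline\zeta)+c\,\Theta(U)+O\big(N^{-1/2}(1+\|R\|)^3\big)\Big).
\]
For small $r$ this is dominated by a fixed Gaussian function of $R$, so dropping the error term and extending the range of $R$ changes its integral by $o(1)$. The integral over all Hermitian $R$ is then
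\[
\Big(\frac{\pi}{2\eta^2a}\Big)^{k^2/2}\exp\Big(\sum_i\chi_i+\sigma\Theta(U)\Big).
\]
At $P=\eta$ the volume element is $dQ=\eta^{k^2}N^{-k^2/2}(2\pi)^{k(k+1)/2}J_k^{-1}\,dU\,dR$, where $J_k=\prod_{i<k}i!$ and $dU$ is the Haar probability measure. This region thus contributes
\begin{equation}\label{F}
\Big(\frac Na\Big)^{k^2/2}\frac{(2\pi)^{k/2}}{J_k}\prod_{i=1}^k\Big(e^{-N\eta^2+\chi_i}\,\cD(B-z_i)\Big)\left(\int e^{\sigma\Theta(U)}\,dU+o(1)\right).
\end{equation}

It remains to bound the region $\|P-\eta\|>r$. Let $x_i$ be the eigenvalues of $P$ and $s_l$ the singular values of $B$. At $\zeta=0$ the matrix in (\ref{det}) has singular values $(x_i^2+s_l^2)^{1/2}$, each twice, and $\zeta$ changes them by at most $\theta=L/\sqrt N$. Since $(y+\theta)^2\le(1+\theta)(y^2+\theta)$, the integrand of (\ref{dual}) has modulus at most
\[
\exp\Big(N\sum_i\Psi(x_i^2+\theta)+O(\sqrt N)\Big),\qquad\Psi(y)=\av{\log(B^*B+y)}-y.
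\]
The function $\Psi$ is concave, uniformly so on bounded intervals, and $\Psi'(\eta^2)=O(1/N)$. Hence, for some constant $\kappa>0$,
\[
\Psi(y)\le\Psi(\eta^2)-\kappa\min\big(|y-\eta^2|,|y-\eta^2|^2\big)+O(1/N).
\]
So this region contributes at most $\exp(kN\Psi(\eta^2)-\kappa'N)$ with $\kappa'>0$. The prefactor in (\ref{F}) is $\exp(kN\Psi(\eta^2)+O(\sqrt N))$, and therefore $F(B)$ is given by (\ref{F}).

\emph{Step 4: conclusion.} Insert (\ref{mass}) and (\ref{F}) into (\ref{exact}), and apply (\ref{ratio}). The factors $e^{N\eta^2-\chi_i}$ cancel, as do the powers of $N$, $a$ and $2\pi$. What remains is
\[
N^{-k}p_k=\pi^{-k}\sigma^{k(k+1)/2}J_k^{-1}\prod_{i<l}|\zeta_i-\zeta_l|^2\int e^{\sigma\Theta(U)}\,dU+o(1).
\]
The Harish-Chandra--Itzykson--Zuber formula
\[
\int e^{\sigma\Tr\zeta_U\overline\zeta}\,dU=\frac{J_k\det[e^{\sigma\zeta_i\overline\zeta_l}]}{\sigma^{k(k-1)/2}\prod_{i<l}|\zeta_i-\zeta_l|^2}
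\]
turns this into the stated determinant.
\end{proof}

\subsection{Proof of exchange of limits and universality}
The conclusions of Theorems 2--4 concern bounded functions of $X_N$. By Theorem 1 and A1, we may therefore assume that $X_N=D_N+\sqrt t\,A_N$.

It is enough to show that every subsequence has a further subsequence along which the required limit or bound holds. In the complex case, compactness lets us choose one along which the $*$-distribution of $D_N$ converges in law to a random $d\in\cM$. By Skorokhod's representation we may take this convergence to be almost sure, with the $A_N$ independent of all the $D_N$. We then condition on the sequence $(D_N)$, apply the previous subsection, and average by bounded convergence.

If A4 holds, then $\alpha_t+\beta_tj$ is almost surely equal to the limit in A4. In that case $\rho_t$ and the bulk are non-random and do not depend on the subsequence.

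\begin{proof}[Proof of Theorem 2]
By asymptotic freeness and \'Sniady's theorem, the integral in (i) converges in conditional probability to
\[
\frac1{2\pi}\int\Delta\varphi(\lambda)\,\big(\Phi_t(\lambda,0+)-\Phi_t(\lambda,\eps)\big)\,d^2\lambda.
\]
Lemma 2(iii) bounds this as required. Part (ii) follows from \'Sniady's theorem and Lemma 2(i)--(ii), with $\rho=\rho_t$.
\end{proof}

\begin{proof}[Proof of Theorem 3]
Condition on $(D_N)$, and let $\lambda$ lie in the bulk of $d$. The traces $\av H$, $a$, $b$ and $c$ of $D_N$ converge to those of $d$, locally uniformly in $\eta>0$. As $\av H$ is strictly decreasing in $\eta$, the equation $t\av H=1$ for $D_N$ has a root for large $N$, which converges to the positive root for $d$. So Lemma 3 applies, and by Lemma 2 its parameter $\sigma$ tends to $\pi\rho_t(\lambda)$.

All correlation functions of the points $\sqrt{\pi N\rho_t(\lambda)}\,(\lambda_i-\lambda)$ thus converge locally uniformly to those of $\Gin$. The latter are bounded by $\pi^{-k}$, so the method of moments gives convergence in law. This proves (ii).

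For (i), we continue to condition on $(D_N)$. The eigenvalue $\lambda_I$ has density $p_1/N$, which converges to $\rho_t$ on the bulk. The bulk has full mass, so the convergence holds in $L^1$. Given $\lambda_I=\lambda$, the other eigenvalues have correlation functions $p_{k+1}(\lambda,\cdot)/p_1(\lambda)$. By Lemma 3, after centring at $\lambda$ and scaling by $\sqrt{\pi N\rho_t(\lambda)}$, they converge in law to $\Gin^0$. Finally, $\varrho_\eps(\,\cdot\,;X_N)\to\rho_{t,\eps}$ locally uniformly in probability.

It follows that, along the subsequence, $\Xi_{N,\eps}$ converges in law to $\Gin^0$ dilated by an independent factor $\sqrt\Lambda$. Here $\Lambda=\rho_{t,\eps}(\lambda)/\rho_t(\lambda)$, with $\lambda$ drawn from $\rho_t$. Whatever the subsequence,
\[
\E|\Lambda-1|\le\sup_{d\in\cM}\|\rho_{t,\eps}-\rho_t\|_{L^1},
\]
and this tends to zero with $\eps$ by Lemma 2(iii).
\end{proof}

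\begin{proof}[Proof of Theorem 4]
Now $M_1=D+\sqrt t\,G$, where $D$ is Hermitian and bounded, and $G$ is an independent GUE matrix. As above, we may assume that the spectral distribution of $D$ converges almost surely, and condition on $D$. The limit for $M_1$ is then a free convolution with a semicircle law, and so has a continuous density \cite{Biane}. By hypothesis it is almost surely the given non-random limit.

We now apply the theorem of Shcherbina \cite{Shch}. It states that if the spectral distributions of deterministic Hermitian matrices converge to a compactly supported measure, then their sums with a GUE matrix have sine-kernel correlation functions at every point where the limiting density is positive. The method of moments gives conditional convergence in law, and averaging over $D$ completes the proof.
\end{proof}

\subsection{Proof of the norm bound}
It remains to verify A1 for the first example. We use the Dyson--Schwinger equations, following an idea of Guionnet and Maurel-Segala \cite{GMS}.

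\begin{lem}
For the potential (\ref{pot}) there is a constant $R$ such that $\Pb(\|X_N\|^2>2R)\le N2^{-\lfloor\sqrt N\rfloor}$.
\end{lem}

\begin{proof}
Let $S=\re\av V$, $\mu_n=\av{(X^*X)^n}$ and $F_l=X(X^*X)^l$. Direct calculation gives
\[
N^{-2}\operatorname{div}F_l=2\sum_{i=0}^l\mu_i\mu_{l-i},\qquad d\mu_n[F_l]=2n\mu_{n+l}.
\]
With $P=XX^*$ and $Q=X^*X$, the derivative of $\av{(P-Q)^2}$ along $F_l$ is $4\av{(P-Q)(P^{l+1}-Q^{l+1})}$. This is non-negative, because $y^{l+1}$ is increasing for $y\ge0$. By H\"older's inequality for Schatten norms, a monomial of degree $i<2p$ in $V_0$ contributes at most $C\av{|X|^{2l+i}}$ in modulus, with $C$ independent of $l$. Comparing the resulting functions of a single singular value, we find a constant $C_2$ such that
\[
dS[F_l]\ge g_1\mu_{l+1}-C_2^{l+1}\qquad\text{for all }l\ge0.
\]
Let $\Pi=\prod_i\mu_{n_i}$. Integration by parts with the vector field $\Pi F_l$ gives
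\begin{equation}\label{DS}
g_1\E[\mu_{l+1}\Pi]\le C_2^{l+1}\E\Pi+2\sum_{i=0}^l\E[\mu_i\mu_{l-i}\Pi]+\frac2{N^2}\sum_in_i\,\E\Big[\mu_{n_i+l}\prod_{i'\ne i}\mu_{n_{i'}}\Big].
\end{equation}
Put $w_n=R^n/(n+1)^2$. We claim that the expectation of a product of the $\mu_n$ is at most the corresponding product of the $w_n$, provided that the indices sum to at most $\sqrt N$. We use induction on this sum, which is smaller in every term on the right of (\ref{DS}) than on the left. By the inductive hypothesis, the three terms divided by $w_{l+1}\prod_iw_{n_i}$ are at most
\[
(l+2)^2(C_2/R)^{l+1},\qquad C/R,\qquad 2(l+2)^2N^{-3/2}/R.
\]
For large $R$ their sum is less than $g_1$, which proves the claim. In particular $\E\|X_N\|^{2n}\le NR^n$ for $n=\lfloor\sqrt N\rfloor$, and Markov's inequality finishes the proof.
\end{proof}

\section{Discussion}
We have shown that a matrix whose log-density is analytic in the sense of A3 contains an independent Gaussian matrix of fixed strength. Questions about such ensembles then become questions about a deterministic matrix plus Gaussian noise. The sum rule describes that problem globally, and Lemma 3 describes it locally. In particular, the hypercomplex part of the quaternionic Green's function marks out a region which carries the whole limiting density, and throughout which the statistics are those of Ginibre.

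The results have several limitations. First, we do not prove A4 for a general non-convex potential. This is a question about the convergence of $*$-moments, and it is the reason for giving Theorems 2(i) and 3(i) in a form that does not require a limit.

Second, we treat only the bulk, and only complex matrices. The proof of Theorem 1 uses nothing about the space beyond (\ref{basic}), so it applies to real matrices as well, but Lemma 3 would have to be replaced. At the edge one would also need to know that the spectrum of $D_N$ keeps away from the point considered, and the decomposition alone does not tell us this.

Third, A2 and A3 exclude hard constraints. The single ring model with prescribed singular values is not covered, nor are models whose singular values press against a wall. For smooth potentials that are not analytic, one can only expect a truncation of (\ref{rec}) to give a Gaussian component that vanishes with $N$. A local law for $D_N$ would then be needed as an additional input.

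Finally, since Theorem 1 holds in total variation, it is not limited to eigenvalues. Any limit law for eigenvector overlaps or small singular values of $D+\sqrt t\,A_N$, if proved uniformly over bounded $D$, transfers to all the ensembles considered here.

\end{document}
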